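\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\MM}{\mathsf M}
\newcommand{\UU}{\mathsf U}
\newcommand{\BA}{\mathbf A}
\newcommand{\st}{\mathbf s}
\newcommand{\SLE}{\mathrm{SLE}_6}

\title{On the winding of monochromatic arms\\ for 2D critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the event that an annulus is crossed by $j\ge2$ disjoint black
arms in critical percolation, weighted by $e^{\lambda\Theta}$, where $\Theta$
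is the largest winding angle that such arms achieve. We determine the
corresponding exponent for every $j$ and every real $\lambda$. It equals
$(x^2-1)/12-3\lambda^2/x^2$, where $x$ is the parameter at which an explicit
integral operator has spectral radius one. The number $x$ lies strictly between
$j$ and $j+1$, and it takes every value in this interval as $\lambda$ varies.
The inequalities of Beffara and Nolin are the case $\lambda=0$. We deduce a law
of large numbers for the set of available winding angles, and a large deviation
principle for its maximum.
\end{abstract}

\section{Introduction}

Critical site percolation on the triangular lattice has a conformally invariant
scaling limit \cite{Smi}, and much of its geometry is summarized by arm
exponents. These give the decay of the probability that an annulus of large
ratio $N$ is crossed by $j\ge2$ disjoint paths of prescribed colors. When both
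colors appear, the exponent is $\alpha_j=(j^2-1)/12$ \cite{ADA,SW}. When all the
paths are black, Beffara and Nolin \cite{BN} proved that there is an exponent
$\alpha'_j$, and that
\begin{equation}\label{eq:BN}
\alpha_j<\alpha'_j<\alpha_{j+1}.
\end{equation}

Radhakrishnan and Tassion \cite{RT} later found another approach to the first
inequality. Nolin, Qian, Sun and Zhuang \cite{NQSZ} computed $\alpha_2'$ by
means of Liouville quantum gravity (LQG). Sun, Xu and Zhuang \cite{SXZ} obtained
the limiting two-arm probability for every annulus, and Miller and Werner
\cite{MW} recovered $\alpha'_2$ by stochastic calculus. Recently, Cai \cite{Cai}
identified $\alpha_3'$ as a spectral threshold for an explicit family of
operators, and gave a characterization of the same kind, with a sketch of proof,
for $j\ge4$.

The argument of \cite{BN} explains the first inequality in \eqref{eq:BN} by
winding. Arms of two colors block each other, so the configuration determines
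their winding angle. This angle has Gaussian fluctuations \cite{Yao13}, with a
predicted variance of $(6/j^2)\log N$ \cite{WW,DB}; see \cite{Yao18} for the
case $j=2$. Black arms can be rerouted, and their possible angles fill an
interval whose length is of order $\log N$ \cite{BN}. As far as we know, neither
the growth rate of this interval nor the cost of an atypical winding has been
determined.

In this paper we determine both, for every $j\ge2$, and we show that
\eqref{eq:BN} holds at every winding. The main idea is to couple percolation
with a \emph{twisted} LQG surface, on which lengths are multiplied by a constant
each time one goes around the annulus. On such a surface, winding is converted
into length, and lengths can be computed with stable processes.

Complex parameters that account for winding appear in the physics derivation of
Duplantier and Binder \cite{DB}, and free fields with an added multiple of
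$\arg z$ are used in imaginary geometry \cite{IG4}. Changing a welding identity
by a Girsanov transform is a technique of \cite{AHS}. The use of the Brownian
annulus for crossing events comes from \cite{ARS,SXZ}, and it is also the
setting of \cite{Cai}.

\section{Background}

\subsection{The setting}

We work with site percolation on the triangular lattice at $p=1/2$, and we view
sites as hexagons. The integer $j\ge2$ is fixed. We write $S_{n,N}$ for the
annulus of radii $n<N$, where $n$ is large enough for $j$ arms to fit, and
$A(n,N)$ for the event that $j$ disjoint black paths cross it. The
\emph{winding angle} of an arm is the variation of the argument from its inner
end to its outer end. Let $I(n,N)$ be the set of the winding angles of all the
arms that belong to a collection of $j$ disjoint black arms. We set
\[
\Theta(n,N)=\max I(n,N),\qquad
Z_\lambda(n,N)=\EE\bigl[e^{\lambda\Theta(n,N)};A(n,N)\bigr].
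\]
The letter $C$ denotes positive constants that may change from line to line and
do not depend on the radii.

We use freely the RSW estimates, the Harris and BK inequalities,
quasi-multiplicativity and Menger's theorem (see \cite{BN}). We also need two
facts about the scaling limit.

\begin{enumerate}
\item \emph{Convergence of exploration paths} \cite{Smi,CN06,CN07}. Draw
finitely many exploration paths, each in a Jordan domain cut out by the previous
ones and stopped when it reaches a given arc. As the mesh tends to $0$, they
converge jointly to successive $\SLE$ curves. In a coupling where the
convergence is uniform, every point at which a limiting curve touches the
boundary of its domain is a limit of sites at which the lattice path does. The
statement is local, so it also applies to domains of a covering surface that
project injectively.

\item \emph{Locality} \cite{LSW}. An $\SLE$ does not depend on its target, nor
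on the part of the domain that it has not yet reached. In particular, two such
curves, stopped at stopping times, can be drawn in either order on the event
that they and the regions they swallow are disjoint.
\end{enumerate}

\subsection{Stable processes and the Brownian annulus}\label{sec:prelim}

Let $L$ be the L\'evy process without positive jumps such that
$\EE e^{\mu L_t}=\exp(t\mu^{3/2})$. Its jumps of size $-u$ have intensity
$\Pi(u)=\frac{3}{4\sqrt\pi}u^{-5/2}$. Let $R$ be an independent copy of $L$. We
denote by $\MM$ the infinite measure obtained by stopping $(L,R)$ at a time $t$
sampled from Lebesgue measure. For such a pair of paths and $s\le t$, put
\[
X_s=-\inf_{[0,s]}L,\qquad W_s=L_s+X_s,\qquad d=-\inf_{[0,t]}R,\qquad
Y_s=d+\inf_{[s,t]}R .
\]
The following facts are classical \cite[Chapters VI--VIII]{Ber}.

\begin{enumerate}
\item[(S1)] The hitting times $H_c$ of the levels $c>0$ by $L$ form a
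subordinator with $\EE e^{-zH_c}=\exp(-cz^{2/3})$. The density $p_c(t)$ of $H_c$
is $c/t$ times the density of $L_t$ at $c$. The times of increase of $X$ form
the closed range of a stable subordinator of index $1/3$, and $X$ a.s.\ misses
any given positive value.

\item[(S2)] Let $\UU_c$ be the law of $(c-L_{(H_c-s)-})_{s\le H_c}$, a positive
path from $0$ to $c$. Cutting it at last passage times gives independent paths
of the same kind. The path $L$, stopped at a Lebesgue time, consists of two
independent parts. The first is a Poisson sequence of excursions above the
infimum, stopped at a Lebesgue local time. The second is sampled from
$\int\UU_c\,dc$. An excursion is a path of law $\UU_a$ followed by a jump
$-(a+b)$, with intensity $\Pi(a+b)\,da\,db$.

\item[(S3)] For $\mu,z>0$,
$\displaystyle\int_0^\infty e^{-zt}\,\EE[e^{-\mu X_t};W_t\in dw]\,dt
=\frac{\mu-z^{2/3}}{\mu^{3/2}-z}\,e^{-wz^{2/3}}\,dw$.
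\end{enumerate}

We identify an annulus of ratio $e^T$ with a cylinder of circumference $2\pi$
and \emph{height} $T$. Its universal cover is a strip with an outer side and an
inner side. The horizontal coordinate is called $\arg$ and increases to the
right, and $\tau$ is the translation by one turn to the right.

Let $\phi$ be the free-boundary Gaussian free field on the cylinder for the form
$\langle f,g\rangle=\frac{3}{4\pi}\int\nabla f\cdot\nabla g$. With this
normalization, $\sqrt{8/3}$-LQG lengths are given by $e^{\phi}|dz|$, and a
conformal map $F$ changes the field into $\phi\circ F+\frac53\log|F'|$. An
independent $\SLE$ is parametrized by its quantum natural time \cite{DMS}.
Lengths and times are local functions of the field. Adding a continuous function
$g$ to the field multiplies them by $e^g$ and $e^{3g/2}$, respectively. The
averages of $\phi$ on horizontal circles form a Brownian motion of variance
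$2/3$ per unit height. They are independent of the rest of the field, which we
call its lateral part.

The \emph{Brownian annulus of perimeter $\ell$} has the following law
$\BA_0^\ell$. The height $T$ has density proportional to
$e^{-T/12}\prod_{m\ge1}(1-e^{-2mT})$. The field is $\phi$, with the additive
constant that gives length $\ell$ to the outer circle. A root $o$ is sampled
from the length measure of that circle. The next theorem collects our inputs
from LQG.

\begin{theorem}\label{thm:input}
Consider a Brownian disk of perimeter $\ell$.
\begin{enumerate}
\item[(a)] \cite[Theorem 1.3 and Section 7]{ARS} Sample an independent loop
from Werner's measure \cite{Wer} in the disk. The annulus between the boundary
and the loop has law $C\,\Pi(b)\Pi(\ell)^{-1}\BA_0^\ell$, where $b$ is its inner
length.
\item[(b)] \cite[Theorems 1.1 and 1.2]{GM} Run an independent $\SLE$ between
two points that cut the boundary into arcs of lengths $u$ and $v$. On the event
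that it is still running at time $t$, the changes of its left and right boundary
lengths have the law of $(L,R)$ weighted by
\[
\Pi(\ell+L_t+R_t)\,\Pi(\ell)^{-1}\,
\mathbf 1\{\inf\nolimits_{[0,t]}L>-u,\ \inf\nolimits_{[0,t]}R>-v\}.
\]
Given these lengths, the unexplored region is a Brownian disk.
\end{enumerate}
\end{theorem}

\subsection{Statement of the results}

\begin{theorem}\label{thm:exist}
There is a concave function $\lambda\mapsto\alpha'_j(\lambda)$ from $\RR$ to
$\RR$ such that $Z_\lambda(n,N)=N^{-\alpha_j'(\lambda)+o(1)}$ as $N\to\infty$,
for every fixed $n$.
\end{theorem}

Thus $\alpha'_j(0)=\alpha'_j$. For real $x>0$, let
\[
\alpha_x(\lambda)=\frac{x^2-1}{12}-\frac{3\lambda^2}{x^2}.
\]
For $x=j$, this is the exponent predicted for $j$ polychromatic arms with the
same weight \cite{WW,DB}. We shall see that $j$ black arms behave like a
non-integer number of polychromatic arms.

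Put $\psi(z)=\sin(2\pi z/3)/\sin(\pi z)$. For real $x,y$ with $|x|<j+1$, set
\[
q=e^{2\pi y/(3j)},\qquad h=\frac{x}{2j+2},\qquad \Delta=h+i\RR .
\]
Define an operator on $L^2(\Delta^{j-1})$ by
\begin{equation}\label{eq:op}
\mathcal K_{x,y}f(a_1,\dots,a_{j-1})=\sqrt3\,\psi(s)\int_\Delta
\psi(s-a_j)\,q^{s-a_j}f(a_2,\dots,a_j)\,\frac{da_j}{2i\cos\pi a_j},
\end{equation}
where $s=x/2-a_1-\dots-a_{j-1}$. Let $\rho_j(x,y)$ be its spectral radius. Our
main result is the following.

\begin{theorem}\label{thm:main}
Let $j\ge2$.
\begin{enumerate}
\item[(i)] For every $y\in\RR$, the equation $\rho_j(x,y)=1$ has a unique
solution $x_j(y)$ in $(j,j+1)$. The function $x_j$ is analytic. It tends to $j$
at $+\infty$ and to $j+1$ at $-\infty$.
\item[(ii)] The map $y\mapsto y\,x_j(y)/6$ is an analytic diffeomorphism of
$\RR$, and
\[
\alpha_j'(\lambda)=\alpha_{x_j(y)}(\lambda)\qquad\text{for }\lambda=y\,x_j(y)/6 .
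\]
\end{enumerate}
In particular,
\begin{equation}\label{eq:main}
\alpha_j(\lambda)<\alpha'_j(\lambda)<\alpha_{j+1}(\lambda)\qquad
\text{for all }\lambda\in\RR,
\end{equation}
and neither $j$ nor $j+1$ can be replaced in these bounds by a number between
them.
\end{theorem}

\begin{corollary}\label{cor}
The number $v_j=-x_j'(0)$ is positive. Conditionally on $A(n,N)$, as
$N\to\infty$:
\begin{enumerate}
\item[(a)] the set $I(n,N)/\log N$ converges in probability to $[-v_j,v_j]$ for
the Hausdorff distance;
\item[(b)] $\Theta(n,N)/\log N$ satisfies a large deviation principle with speed
$\log N$ and rate function
$\theta\mapsto\max_\lambda(\alpha_j'(\lambda)+\lambda\theta)-\alpha'_j$.
\end{enumerate}
For $\theta\ge0$, the probability that there are $j$ disjoint black arms winding
by at least $\theta\log N$ is $N^{-\beta_j(\theta)+o(1)}$, where
$\beta_j(\theta)=\max_{\lambda\ge0}(\alpha'_j(\lambda)+\lambda\theta)$ satisfies
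\[
\frac{j^2(1+\theta^2)-1}{12}<\beta_j(\theta)<\frac{(j+1)^2(1+\theta^2)-1}{12}.
\]
\end{corollary}

At $\lambda=0$, Theorem \ref{thm:main} describes $\alpha'_j$ in the same spirit
as \cite{Cai}; the new content is the dependence on $\lambda$. As in \cite{Cai},
the description is spectral, and we do not have a closed form for $x_j(y)$.

Section \ref{sec:arms} describes the arms that achieve $\Theta$ in terms of
stable processes. Section \ref{sec:op} studies the resulting operator and proves
part (i) of Theorem \ref{thm:main}. Section \ref{sec:proof} proves part (ii).
The proof of Theorem \ref{thm:exist} is postponed to Section \ref{sec:exist}.

\section{The most winding arms}\label{sec:arms}

\subsection{An exact exchange of colors}

Lift $S_{n,N}$ and its coloring to the strip, and fix a vertex $o$ of the outer
side that separates two hexagons. A \emph{crossing} is a self-avoiding path of
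sites, together with an initial edge on the outer side and a final edge on the
inner side. We write $\gamma\le\gamma'$ if $\gamma'$ lies weakly to the right of
$\gamma$, and $\gamma<\gamma'$ if they are also disjoint.

A \emph{family} is a sequence of crossings $(\gamma_i)_{i\in\mathbb Z}$ such
that $\gamma_{i-1}<\gamma_i$, $\gamma_{i+j}=\tau\gamma_i$, and $\gamma_1$ starts
to the right of $o$. All objects indexed by $i$ will be periodic in this sense.
The event $A(n,N)$ occurs if and only if there is a black family. \emph{Slice
$i$} is the set of sites lying strictly to the right of $\gamma_{i-1}$ and weakly
to the left of $\gamma_i$. Slices $1,\dots,j$ project onto a partition of the
annulus.

Let $\sigma$ be a $j$-periodic sequence of colors. A family is
\emph{$\sigma$-tight} if $\gamma_0$ starts to the left of $o$ and, for
$1\le i\le j$, $\gamma_i$ is the leftmost crossing of color $\sigma_i$ that is
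$>\gamma_{i-1}$ (and starts to the right of $o$, if $i=1$). For given crossings,
the $i$th condition depends only on the colors in slice $i$.

The \emph{exploration path} $\eta_i$ of a tight family starts at the outer end
of $\gamma_{i-1}$, or at $o$ if $i=1$. It keeps the color $\sigma_i$ on its
right and the other color on its left, and stops at the inner side. For this
purpose, $\gamma_{i-1}$ and the outer side to the left of the starting point
receive the color opposite to $\sigma_i$, and the rest of the outer side
receives $\sigma_i$. For $2\le i\le j$, the first site met by $\eta_i$ is by
convention the first site of $\gamma_{i-1}$. The path $\eta_i$ stays between
$\gamma_{i-1}$ and $\gamma_i$. It meets every site of $\gamma_i$, and it meets
the sites of each of these two crossings in their order.

\begin{definition}
A \emph{deadlock} is a periodic sequence of sites $z_i\in\gamma_{i-1}$ such
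that, for every $i$, the path $\eta_i$ meets $z_i$ before it first meets
$z_{i+1}$.
\end{definition}

The next lemma is related to the lattice structure of planar flows \cite{KNK}.

\begin{lemma}\label{lem:min}
On $A(n,N)$, there is exactly one black tight family without deadlock. It
satisfies $\gamma_i\le\gamma_i'$ for every black family $\gamma'$. Moreover,
every site of $\gamma_i$ is the end of a path from the outer side that goes
through consecutive slices $m,\dots,i$ and is white except for its last site in
each slice.
\end{lemma}

We call this family \emph{minimal}, and such a path a \emph{spiral}.

\begin{proof}
Choose a black family that minimizes the sum, over $1\le i\le j$, of the signed
areas between a fixed crossing and $\gamma_i$. It is tight, for otherwise we
could shift the indices, or move one crossing and its translates to the left.

Suppose that it has a deadlock. The sites on the right of $\eta_i$, up to its
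first visit to $z_i$, connect the outer side to $z_i$ by a black path in slice
$i$. This path meets $\gamma_i$ only before $z_{i+1}$. Continue it along
$\gamma_{i-1}$ from $z_i$ onwards. The crossings $\gamma'_i$ obtained in this
way are disjoint, and they form a black family with $\gamma_i'\le\gamma_i$ and
$z_{i+1}\notin\gamma'_i$. This contradicts minimality.

Now take any black tight family without deadlock. For $z\in\gamma_i$, let $g(z)$
be the last site of $\gamma_{i-1}$ met by $\eta_i$ before it first meets $z$.
The white sites on the left of $\eta_i$ connect $g(z)$ to $z$. If $g(z)$ is
undefined, then $i=1$ up to translation, and these sites connect $z$ to the
outer side on the left of $o$. The map $g$ preserves the order along crossings.
If all its iterates at $z$ were defined, the sequence $\tau^mg^{jm}(z)$ would be
monotone in $\gamma_i$, hence eventually constant, and we would get a deadlock.
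So the iteration stops, and it produces a spiral.

Let $\gamma'$ be a black family. By induction along a spiral, its white part in
slice $i$ lies strictly to the left of $\gamma'_i$, and its last site in that
slice lies weakly to the left of $\gamma_i'$. Thus every site of $\gamma_{i-1}$
is weakly to the left of $\gamma'_{i-1}$, so $\gamma_{i-1}<\gamma'_i$. Tightness
gives $\gamma_i\le\gamma'_i$, and uniqueness follows.
\end{proof}

In particular, $\Theta(n,N)$ differs by at most a constant from the winding
angle of the path $\eta_1$ of the minimal family.

Take $\sigma_1=\dots=\sigma_{j-1}$ black and $\sigma_j$ white. For given
crossings, we flip the colors in slice $j$, as in the color exchange of
\cite{ADA,SW}. This preserves the measure and the exploration paths, and it maps
the event that the family is black and tight onto the event that it is
$\sigma$-tight.

A $\sigma$-tight family is unique and can be explored. Indeed, $\gamma_0$ is
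white, so $\gamma_1$ is the leftmost of all black crossings starting to the
right of $o$. Hence $\eta_1$ is the usual exploration path from $o$. Then
$\eta_2,\dots,\eta_j$ are drawn in turn, $\eta_i$ in the unexplored region
between $\eta_{i-1}$ and $\tau\eta_1$. The family exists if and only if this
exploration \emph{succeeds}, in the following sense:
\begin{itemize}
\item $\eta_1$ reaches the inner side without swallowing the whole outer circle;
\item none of $\eta_2,\dots,\eta_{j-1}$ runs into the white left boundary of
$\tau\eta_1$.
\end{itemize}
The last path $\eta_j$ is allowed to bounce on that boundary. Summing over
families and using Lemma \ref{lem:min}, we obtain:

\begin{lemma}\label{lem:switch}
The law of the exploration paths of the minimal family, restricted to $A(n,N)$,
is the law of the above exploration, restricted to success and to the absence of
deadlock.
\end{lemma}

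In the scaling limit, the exploration consists of $j$ successive $\SLE$ curves,
with the same definition of success. For $2\le i\le j$, the curve $\eta_i$ starts
from the rightmost point of $\eta_{i-1}$ on the outer side. We denote its
lifetime by $\zeta_i$.

Almost surely, $\eta_i$ visits each point of $\eta_{i-1}$ at most once. For
$2\le i\le j$, this is because $\SLE$ has no double point on the boundary. For
$i=1$, the points of the left boundary of $\eta_1$ are visited in order, so only
countably many of them are visited twice, and $\eta_0$ a.s.\ avoids those.

A periodic sequence of points $z_i\in\eta_{i-1}\cap\eta_i$ is a \emph{weak
deadlock} if each $\eta_i$ visits $z_i$ no later than some visit to $z_{i+1}$.
It is a \emph{strict deadlock} if each $\eta_i$ visits $z_i$ strictly before
every visit to $z_{i+1}$.

\subsection{Twisted annuli}

Fix $y\in\RR$ and put $\kappa=e^{-2\pi y/3}$. Let
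$\BA_0=\int_0^\infty\BA_0^\ell\,d\ell$. We define $\BA_y$ as the image of
$e^{-y^2T/12}\BA_0$ under
\[
\phi\longmapsto\phi-\tfrac y3\arg,
\]
where $\arg o=0$. The new field lives on the strip, and $\tau$ multiplies its
lengths by $\kappa$. Its \emph{perimeter} is the length of the outer side
between $o$ and $\tau o$. The ratio of the new perimeter to the old one lies
between $1$ and $\kappa$, and it does not depend on the additive constant.
Therefore $\BA_y=C\int\BA_y^\ell\,d\ell$, where $\BA_y^\ell$ is a probability
measure on twisted annuli of perimeter $\ell$. Moreover,
\begin{equation}\label{eq:compare}
\begin{gathered}
\text{the law of $(T,\ \phi\text{ modulo constants},\ o)$ under $\BA_y^\ell$}\\
\text{is within constant factors of its law under $e^{-y^2T/12}\BA_0^1$.}
\end{gathered}
\end{equation}

Seen from the root, the field under $\BA_0$ is a free field with a Lebesgue
additive constant, weighted by $e^{\phi(o)}$. A horizontal translation changes
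$\arg$ by a constant, which the additive constant absorbs. So $\BA_y$ is the
Palm measure, for the outer length, of a translation invariant measure on
fields. In particular, moving the root by a given length gives again a twisted
annulus, with the corresponding new perimeter.

\begin{lemma}\label{lem:one}
Under $\BA_y^\ell$, run an independent $\SLE$ from $o$ towards the inner side,
up to a time $t$ sampled from Lebesgue measure. Restrict to the event that it
has neither reached the inner side nor swallowed the whole outer circle. Let $L$
and $R$ be the changes of its left and right boundary lengths, computed on the
lift that starts at $o$. Then $(L,R)$ has law $\MM$ restricted to
$\{\kappa X_t+d<\ell\}$. Given $(L,R)$, the unexplored annulus, rooted at the
tip, has law $\BA_y^{\ell+\kappa L_t+R_t}$.
\end{lemma}

\begin{proof}
Let first $y=0$. Fill the hole, using Theorem \ref{thm:input}(a), and aim the
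curve at a given point of the outer circle. Consider the event that the loop
lies in the unexplored region at time $t$. Werner's measure satisfies
restriction, so on this event we may apply part (b) and then part (a) again. The
factors $\Pi$ cancel. This proves the claim on the event that the target is not
swallowed, and countably many targets cover all cases.

For general $y$, we integrate over $\ell$; by scaling, nothing is lost. The
claim becomes the following: the pair formed by the paths and the unexplored
annulus has law $\MM\otimes\BA_y$, restricted to the event that the two arcs
created by the curve do not overlap. These are the arcs of lengths $W_t$ and
$Y_t$ on the left and on the right of the tip.

Let $\chi$ be a smooth function on the strip, with zero normal derivative, such
that $\chi(o)=0$ and $\chi\circ\tau=\chi+\log\kappa$. Put
$G_\chi(\phi)=\exp(-\langle\phi,\chi\rangle-\frac12\langle\chi,\chi\rangle)$,
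the forms being computed over one period. Then
\begin{equation}\label{eq:gir}
\text{under $G_\chi\BA_0$, the field $\phi+\chi$ has law $\BA_y$.}
\end{equation}
Indeed, $g=-\frac y3\arg-\chi$ is periodic and vanishes at $o$. The function
$\arg$ is orthogonal to periodic functions, and
$\langle\frac y3\arg,\frac y3\arg\rangle=y^2T/6$. Hence
$G_\chi=e^{-y^2T/12}\exp(\langle\phi,g\rangle-\frac12\langle g,g\rangle)$, and
\eqref{eq:gir} is the Cameron--Martin formula.

Under $\BA_0$, let $F$ be the conformal map from a cylinder onto the unexplored
annulus that sends the outer point of argument $0$ to the tip. Let
$\phi'=\phi\circ F+\frac53\log|F'|$. Fix a closed interval $J\subset(0,2\pi)$.
Choose a function $\chi'$ as above that depends only on $\arg$ and is locally
constant outside $J+2\pi\mathbb Z$. We restrict to the event that the two
created arcs stop before reaching $J$.

On this event, $\chi=\chi'\circ F^{-1}$ extends smoothly to the original strip,
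and it vanishes near the lifted hull of the curve. The form is conformally
invariant. Also $\langle\log|F'|,\chi'\rangle=0$: by the Cauchy--Riemann
equations, the flux of $\log|F'|$ through a vertical segment above $J$ is the
total turning of the image of that segment. This image is a simple curve that
meets both sides of the strip perpendicularly, so its total turning is zero.
Therefore $G_{\chi'}(\phi')=G_\chi(\phi)$.

Weight the identity for $y=0$ by this common value. Then add $\chi$ to $\phi$
and $\chi'$ to $\phi'$, which changes neither the time nor $(L,R)$. By
\eqref{eq:gir}, the measure $\MM\otimes\BA_0$ becomes $\MM\otimes\BA_y$.

We claim that the original surface becomes $\BA_y$ as well. The function $\chi$
depends on the curve, which is independent of $\phi$, and on the point at which
we stop, which is not. To deal with this, fix the curve, an initial portion of
it, and a neighborhood $U$ of the hull of this portion. Condition on $\phi|_U$,
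which determines the time along the portion. Two choices of $\chi$ that vanish
on the lift of $U$ differ by a periodic function that vanishes on $U$. By the
Cameron--Martin formula, the conditional measure of $\phi+\chi$ weighted by
$G_\chi$ is the same for both. So \eqref{eq:gir} can be used for each stopping
point separately. Countably many choices of the portion, of $U$ and of $J$ cover
all cases.
\end{proof}

\subsection{The law of the slices}

On a twisted annulus, the \emph{truncated exploration} runs
$\eta_1,\dots,\eta_j$ in turn for times $t_1,\dots,t_j$ sampled from Lebesgue
measure. We keep only the outcomes in which the inner side has not been reached,
the conditions for success have not been violated, and all $j$ tips lie on the
boundary of the unexplored annulus.

Given $j$ pairs of paths $(L^i,R^i)$ with lifetimes $t_i$, put
$\kappa_1=\kappa$, $\kappa_i=1$ for $2\le i\le j$, and
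\[
d_0=\ell-d_1-\dots-d_j,\qquad Y^0=d_0+Y^j,\qquad
c_i=Y^{i-1}_{t_{i-1}}-\kappa_iX^i_{t_i},
\]
where $t_0=t_j$. Let $\MM_\ell$ be the restriction of $\MM^{\otimes j}$ to the
event that $d_0,c_1,\dots,c_j$ are positive. We call
$\st=(c_i,W^i_{t_i})_{1\le i\le j}$ the \emph{state}.

\begin{lemma}\label{lem:slices}
Under $\BA^\ell_y$, the truncated exploration determines paths with law
$\MM_\ell$ that have the following properties.
\begin{enumerate}
\item[(a)] The points of $\eta_{i-1}\cap\eta_i$ lie on a simple curve, along
which we measure positions by length. The furthest position reached by $\eta_i$
by time $s$ is $\kappa_iX^i_s$. The curve $\eta_{i-1}$ visits the positions
below $Y_s^{i-1}$ only before time $s$, and the positions above $Y_s^{i-1}$ only
after time $s$.
\item[(b)] The tips and the last contact points cut the outer boundary of the
unexplored annulus into $2j$ arcs, whose lengths are given by $\st$. Given the
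paths, this annulus is a twisted annulus with the corresponding perimeter.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:one} $j$ times, moving the root in between. Write
$P=\kappa L^1$, $Q=R^j$ and $u=\ell-d_1-\dots-d_{j-1}$. The boundary length
processes have law $\MM^{\otimes j}$, restricted to $c_2,\dots,c_j>0$ and to
\begin{equation}\label{eq:order}
\inf P>-u,\qquad \inf Q>-u-P_{t_1}.
\end{equation}
For $2\le i\le j$, property (a) is the definition of these processes, the simple
curve being the right boundary of $\eta_{i-1}$. In $\MM_\ell$, the roles of $P$
and $Q$ in \eqref{eq:order} are exchanged. We now transform $(P,Q)$ so as to
exchange them, without changing the lifetimes. The process $P$ is a linear time
change of $L$, so (S2) applies to both paths.

Let $m=-\inf P$. If $\inf Q>-(u-m)$, then $\eta_j$ does not touch $\tau\eta_1$
and we do nothing. Otherwise, let $-m'$ be the running infimum of $Q$ just
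before the jump that takes it below $-(u-m)$, and let $-(u-m)-b_0$ be its value
just after. Let $(a_\nu,b_\nu)$ be the parameters in (S2) of the later complete
excursions of $Q$. Cut the part of $P$ that follows its minimum at last passage
times, into pieces of heights $b_0$, then $(b_\nu)$, and a remainder. By (S2),
the pair $(P,Q)$ is then made of:
\begin{itemize}
\item two independent sequences of excursions, of total depths $m$ and $m'$,
with $m+m'<u$;
\item a pair of paths of law $\UU_{a_0}\otimes\UU_{b_0}$ and a jump, with weight
$\Pi(a_0+b_0+u-m-m')\,da_0\,db_0$;
\item a Poisson sequence of pairs of law $\UU_a\otimes\UU_b$, each with a jump,
with intensity $\Pi(a+b)\,da\,db$, stopped at a Lebesgue local time;
\item a final pair sampled from $\iint\UU_a\otimes\UU_b\,da\,db$.
\end{itemize}
The size of each jump is the argument of $\Pi$. This description is symmetric in
the two processes, except that the jumps of the second and third items all belong
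to $Q$. Remove these jumps from $Q$ and insert each of them in $P$, after the
corresponding piece. The new pair has the law \eqref{eq:order} with the roles
exchanged, as required.

These jumps are the times at which $\eta_j$ closes a region against
$\tau\eta_1$. The two sides of such a region have lengths $a$ and $b$. Consider
the simple curve that follows the outer side from $\tau o$ to $\eta_j$, and then
the sides of lengths $a$. Its first part has length $u-m'=d_0$. The remaining
part is measured by the future infimum of the new $Q$. The curve $\tau\eta_1$
reaches a contact point at the corresponding last passage time of $P$, and at
that time the new $P$ has a running infimum equal to minus the position of the
point. This gives (a) for $i=1$. Property (b) follows from Lemma \ref{lem:one}.
\end{proof}

\begin{lemma}\label{lem:ties}
Almost everywhere under $\MM_\ell$, the existence of a weak deadlock and the
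existence of a strict deadlock are both equivalent to the existence of times
$s_i\le t_i$, with $s_0=s_j$, such that
\begin{equation}\label{eq:dead}
\kappa_iX^i_{s_i}\ge Y^{i-1}_{s_{i-1}}\qquad(1\le i\le j).
\end{equation}
Moreover, $X^i$ takes finitely many values at the times of increase of $Y^i$.
\end{lemma}

\begin{proof}
By time reversal and (S1), the times of increase of $Y$ are contained in a
reflected copy of the closed range of a stable subordinator of index $2/3$. They
form a compact subset of $(0,t]$ with finite $2/3$-dimensional Hausdorff
measure, hence with zero $2/3$-capacity. A stable subordinator of index $1/3$
a.s.\ avoids such a set \cite{Haw}. So every time has a neighborhood on which
$X$ or $Y$ is constant, and the last assertion follows by compactness.

By Lemma \ref{lem:slices}(a), a weak deadlock implies \eqref{eq:dead}, and
\eqref{eq:dead} with strict inequalities implies a strict deadlock. Suppose that
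\eqref{eq:dead} holds. Replace $s_i$ by the last time at which $Y^i$ has the
same value, and then by the first time at which $X^i$ has its new value. The
inequalities are preserved. By the previous paragraph, $X^i_{s_i}$ is now
positive, and $X^i_{s_i}$ and $Y^i_{s_i}$ are values that these processes keep
on an interval. There are countably many such values of $Y^{i-1}$, and they do
not depend on $L^i$. By (S1), $\kappa_iX^i$ misses all the positive ones. So the
inequalities are strict.
\end{proof}

We return to the full exploration, and assume that it succeeds. We say that
$t=(t_1,\dots,t_j)$ is \emph{late} if each final piece $\eta_i[t_i,\zeta_i)$,
together with the regions that it swallows, is disjoint from the other curves
and from the regions swallowed by their final pieces. The end points of the $j$
curves are a.s.\ distinct, so every $t$ close enough to $\zeta$ is late. By
locality, on the event that $t$ is late we may draw the truncated exploration
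first and the final pieces afterwards. On that event, the deadlocks of the full
curves are those of the truncated ones.

Let $\mu_T$ be the law of the full exploration in a cylinder of height $T$,
restricted to success and to the absence of weak deadlock. In the continuum,
$\Theta$ denotes the winding angle of $\eta_1$, and we set
$z_\lambda(T)=\mu_T[e^{\lambda\Theta}]$.

\begin{proposition}\label{prop:limit}
For almost every $T$, the law of the exploration paths of the minimal family,
restricted to $A(n,e^Tn)$, converges to $\mu_T$ as $n\to\infty$.
\end{proposition}

We call such a value of $T$ \emph{regular}.

\begin{proof}
Under $\BA_0^1$, consider the event that there is a weak deadlock but no strict
one. By Lemmas \ref{lem:slices} and \ref{lem:ties}, the expected Lebesgue
measure of the set of late $t$ on this event is zero. So the event is
negligible, and it is negligible for almost every given $T$.

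Now use Lemma \ref{lem:switch} and the convergence of exploration paths. A
subsequential limit of lattice deadlocks is a weak deadlock. Conversely, every
contact point is a limit of lattice contacts, so a strict deadlock gives a
lattice deadlock when $n$ is large. The indicator of the absence of deadlock
therefore converges.
\end{proof}

\section{The transfer operator}\label{sec:op}

\subsection{The kernel and its spectral radius}

For $c,w,m>0$, define a positive function $k$ by
\[
k(c,w;m)\,dm\,dw=\int_0^\infty p_c(t)\,\PP(X_t\in dm,\ W_t\in dw)\,dt .
\]
For $q>0$, define an operator on functions of $j+1$ positive variables by
\[
K_qf(c,w_1,\dots,w_j)=\iint_{c',w'>0}k(c,w_1;c'+w')\,
f(qc',w_2,\dots,w_j,w')\,dc'\,dw' .
\]
Put $\omega=e^{2\pi i/3}$ and
$D(r)=\sqrt3\big/\bigl(2\sin\frac{2\pi r}3\,\sin\frac{2\pi(r+1)}3\bigr)$.

\begin{lemma}
For $-3/2<\operatorname{Re}r<1/2$,
\begin{align}
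\EE[X_t^{r+1};W_t\in dw]&=\frac{2\pi D(r)\,dw}{3\,\Gamma(-r-1)\Gamma(r+3/2)}
\int_0^\infty u^{r+1/2}p_{w+u}(t)\,du,\label{eq:mix}\\
\int_0^\infty k(c,w;m)\,m^{r+1}dm&=(r+1)D(r)\,
\frac{(w+\omega c)^r-(w+\bar\omega c)^r}{2i}.\label{eq:mom}
\end{align}
\end{lemma}

\begin{proof}
For $-3/2<r<-1$, we have
$\int_0^\infty\mu^{-r-2}\frac{\mu-1}{\mu^{3/2}-1}\,d\mu=\frac{2\pi}3D(r)$.
Integrating (S3) against $\mu^{-r-2}d\mu$ shows that the two sides of
\eqref{eq:mix} have the same Laplace transform in $t$. The left side is the
Mellin transform of a positive measure, and the right side is analytic in the
stated strip. So the identity extends to that strip.

By Plancherel's formula and (S1),
$\int_0^\infty p_c(t)p_w(t)\,dt
=\frac3{4\sqrt\pi}\operatorname{Im}(w+\bar\omega c)^{-3/2}$.
Integrate \eqref{eq:mix} against $p_c(t)\,dt$. The integral in $u$ is then a
beta integral, which gives \eqref{eq:mom}.
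\end{proof}

For $|x|<j+1$ and $h=x/(2j+2)$, let
\[
\varpi_x(c,w_1,\dots,w_j)=c^{h}\,(w_1\cdots w_j)^{h-1/2}.
\]
This function is homogeneous of degree $(x-j)/2$.

\begin{lemma}\label{lem:PF}
Let $q=e^{2\pi y/(3j)}$ and $\rho=\rho_j(x,y)$.
\begin{enumerate}
\item[(a)] For all $n\ge0$, $K_q^n\varpi_x\le C\rho^n\varpi_x$.
\item[(b)] Let $f,g\ge0$ be functions that do not vanish almost everywhere, with
$f$ homogeneous of degree $(x-j)/2$. Then $\int g\,K_q^nf\ge\rho^n/C$ for large
$n$.
\item[(c)] The function $\rho_j$ is positive, analytic, and log-convex in $x$.
It satisfies $\rho_j(-x,-y)=\rho_j(x,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We let $K_q$ act on the Hilbert space of the functions
$\varpi_xF(\log\frac{w_1}c,\dots,\log\frac{w_j}c)$ with $F\in L^2(\RR^j)$. The
Fourier transform expands them in the monomials $c^b\prod_iw_i^{a_i-1/2}$, where
$a_i\in\Delta$ and $b=x/2-\sum_ia_i$.

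Apply $K_q$ to the monomial with indices $(a_2,\dots,a_{j+1})$, and call $b'$
its exponent in $c$. The integral over $c'+w'=m$ is a beta integral. We then use
\eqref{eq:mom} with $r=b'+a_{j+1}-1/2$, and the Mellin--Barnes formula
\[
\frac{(w+\omega c)^r-(w+\bar\omega c)^r}{2i}=\int_\Delta
\frac{\Gamma(-b)\Gamma(b-r)}{\Gamma(-r)}\,\sin\frac{2\pi b}3\;c^bw^{r-b}\,
\frac{db}{2\pi i}.
\]
We simplify with the reflection formula and the identity
$D(r)\sin\pi r=\sqrt3\,\psi(r+1/2)$. The result is the integral, over
$a_1\in\Delta$, of the monomial with indices $(a_1,\dots,a_j)$ multiplied by
\begin{equation}\label{eq:mellin}
\frac{\Gamma(1+b')\,\Gamma(\frac12+a_{j+1})}{\Gamma(1+b)\,\Gamma(\frac12+a_1)}
\cdot\frac{\sqrt3\,q^{b'}\,\psi(b+a_1)\,\psi(b)}{2i\cos\pi a_1}.
\end{equation}
Since $b+a_1=b'+a_{j+1}$, Stirling's formula bounds \eqref{eq:mellin} by
$C\exp(-|a_1|-|a_{j+1}|-|b'|)$. It follows that $K_q$ is bounded and depends
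analytically on $(x,y)$, and that $K_q^j$ is Hilbert--Schmidt. It also follows
that $K_q^j\varpi_x$ belongs to the Hilbert space, and that $K_q^j$ maps this
space continuously into the functions bounded by a multiple of $\varpi_x$.

In the original variables, $K_q^j$ has a positive kernel. By Jentzsch's theorem,
the spectral radius of $K_q$ is a positive, simple and strictly dominant
eigenvalue, with positive left and right eigenfunctions. This gives (a), (b) and
analyticity, with this eigenvalue in place of $\rho$.

For $n\ge2j$, the trace of $K_q^n$ is a cyclic integral of $n$ factors
\eqref{eq:mellin}. The gamma functions cancel in it, and what is left is the
trace of $\mathcal K_{x,y}^n$. The operator $\mathcal K_{x,y}^{j-1}$ is
Hilbert--Schmidt as well, because $\psi$ and $1/\cos(\pi\,\cdot)$ decay
exponentially on vertical lines. Hence the two operators have the same spectral
radius.

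The symmetry in (c) is the change of variables $a\mapsto-a$ in \eqref{eq:op}.
Finally, let $f$ be $c^{(x-j)/2}$ times the indicator of a cone in which all
ratios of coordinates are bounded, and let $g$ be continuous with compact
support. Then $\int gK_q^nf$ is log-convex in $x$, and its $n$th root tends to
$\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
By \eqref{eq:mom} with $r=0$, we have
$K_q1=\frac3{2\pi}\arg(w_1+\omega c)\le1$. So $K_q$ is the kernel of a killed
Markov chain. At each step, the chain samples $m$ and splits it uniformly into
$c'+w'$. It is killed with probability at least $1/2$ if $w_1\ge c$, and it
survives with probability at least $1/2$ if $w_1\le c$. By \eqref{eq:mom} with
$r=\pm1/4$, there is $B\ge1$ such that
\begin{equation}\label{eq:tight}
\PP\bigl(\text{the step survives and }c/B\le m\le Bc\bigr)\ge1/4
\qquad\text{if }w_1\le c .
\end{equation}

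We first show that $\rho_j(j,y)<1$. Start from any state. With probability at
least $1/2$, the first step is killed or has $w'\ge c'$. Each of the next $j-1$
steps is killed or has $m\le Bc$, with probability at least $1/4$. If the chain
is still alive after this, then $w_1/c$ is bounded below, and so is the
probability that the next step is killed. Thus $\sup K_q^{j+1}1<1$, and Lemma
\ref{lem:PF}(b) gives the claim.

Next, let $p=(x-j)/2$ increase to $1/2$. Let $\mathcal C$ be the cone in which
all ratios of coordinates are at most $B'$, and let $f=c^p\mathbf 1_{\mathcal C}$.
Start in $\mathcal C$. Require that $m\ge m_0c$ at the first step, that
$c/B\le m\le Bc$ at the next $j-1$ steps, and that all $j$ splits fall in the
middle third. If $B'$ is large, the final state is in $\mathcal C$. If $m_0$ is
then chosen large, \eqref{eq:tight} applies to the last $j-1$ steps. Therefore,
on $\mathcal C$,
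\[
K_q^jf\ge C^{-1}\int_{m_0c}^\infty k(c,w_1;m)\,m^{p+1}dm .
\]
By \eqref{eq:mom}, the ratio of the right side to $f$ tends to infinity,
uniformly on $\mathcal C$. By Lemma \ref{lem:PF}(a), $\rho_j(x,y)\to\infty$ as
$x\to j+1$. Log-convexity now gives a unique root $x_j(y)\in(j,j+1)$, at which
$\partial_x\rho_j>0$. The implicit function theorem shows that $x_j$ is
analytic.

Finally, fix $x\in(j,j+1)$. From \eqref{eq:op}, $\rho_j(x,y)\le Cq^h$, which
tends to $0$ as $y\to-\infty$. For $q\ge2B$, take
$f=c^p\mathbf 1\{\max_iw_i\le c\}$. By \eqref{eq:tight}, and since $c'\ge m/2$
with probability $1/2$, we have $K_qf\ge\frac18(q/2B)^pf$. As $f\le\varpi_x$, we
get $\rho_j(x,y)\to\infty$ as $y\to+\infty$. The two limits of $x_j$ follow.
\end{proof}

\subsection{Counting the states without deadlock}

Write $|\st|$ for the sum of the coordinates of a state. Let
$\mathcal C_\varepsilon$ be the set of states whose coordinates are all at least
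$\varepsilon|\st|$.

\begin{proposition}\label{prop:green}
Let $j<x<j+1$ and $\kappa=e^{-2\pi y/3}$. Let $0\le g\le1$ be a function of the
state that is homogeneous of degree $0$, vanishes outside some
$\mathcal C_\varepsilon$, and does not vanish almost everywhere. Then
\begin{equation}\label{eq:green}
\MM_1\bigl[g(\st)\,|\st|^{(x-3j)/2};\ \text{no deadlock}\bigr]<\infty
\quad\Longleftrightarrow\quad x<x_j(y).
\end{equation}
\end{proposition}

\begin{proof}
By scaling, we may replace $\MM_1$ by $\int_1^2\MM_\ell\,d\ell$. Put
$\bar q=\kappa^{1/j}=1/q$, and multiply the lengths of the $i$th pair of paths
by $\bar q^{\,-i}$. This changes the measure by a constant factor and replaces
every $\kappa_i$ by $\bar q$. Let $\mathcal D(\st)$ be the density of the state
on the event that there is no deadlock.

\emph{A series for $\mathcal D$.} From a value $v$ of $Y^i$, go to the last time
$s$ at which $Y_s^i=v$, and then to the value $\bar qX_s^i$ of $Y^{i-1}$. This
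map is nondecreasing. Iterate it cyclically, starting from $Y^j_{t_j}$, and stop
if a value below $d_0$ is produced for $Y^0$. The successive values obtained for
a given $i$ are nonincreasing, and by Lemma \ref{lem:ties} they belong to a
finite set. So the iteration either stops or repeats a value. A repetition gives
\eqref{eq:dead}. Conversely, by monotonicity, \eqref{eq:dead} prevents the
iteration from stopping. Thus there is no deadlock if and only if the iteration
stops.

Under $\MM$, cut the paths at the last time when $Y=Y_t-c$. By (S2) and the
Markov property of $L$, the initial part has law $\MM$ again. The final part is
independent of it and lasts for a time distributed as $H_c$. Suppose that the
initial part ends with $W=w'$. Then the event that $X$ increases by $c'>0$ on
the final part and ends with $W=w$ has density $k(c,w;c'+w')$.

We apply this decomposition at each step of the iteration, conditioning on the
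final values of $(d,Y,X,W)$ in the $j$ initial parts that remain. These values
determine the level of the next cut, so the steps can be carried out in turn.

In the first round, pair $j$ is left as it is and pair $j-1$ is cut with
$c=c_j$. After that, a cut of pair $i$ with outcome $(c',w')$ is followed by a
cut of pair $i-1$ with $c=c_i+\bar qc'$. The outcome $c'=0$ is allowed in this
round. We write $K^{\rm in}$ for the resulting kernel from $\st$ to
$(c,w_1,\dots,w_j)$, where $w_1,\dots,w_j$ are the final values of $W$ in the
remaining parts of pairs $j,\dots,1$. In later rounds, $c'=0$ is a repetition,
and otherwise the next cut has $c=\bar qc'$. So each later step is an
application of $K_{\bar q}$, and
\begin{equation}\label{eq:series}
\mathcal D=C\sum_{n\ge0}K^{\rm in}K_{\bar q}^{jn}\,\Phi .
\end{equation}

Here $\Phi$ is the weight of the remaining parts when the iteration stops. It
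stops when the final value $v_0$ of $Y$ in pair $j$ is smaller than $c$. If
$k^{\rm out}(d,v;u,w)$ denotes the density of $(d,Y_t,X_t,W_t)$ under $\MM$,
then
\[
\Phi(c,w_1,\dots,w_j)=\int\mathbf 1\{v_0<c,\ 1\le\ell\le2\}\,dv_0
\prod_{i=1}^jk^{\rm out}(e_i,v_{i-1};v_i/\bar q,w_i)\,de_i\,dv_i .
\]
In this formula, $\ell$ is a linear combination, with positive coefficients, of
$c-v_0$, $v_j$ and the $e_i$.

\emph{Bounds on the two ends.} Let $j\le x'<j+1$ and $h=x'/(2j+2)\in(0,1/2)$. We
claim that
\begin{equation}\label{eq:top}
\Phi\le C\varpi_{-x'} .
\end{equation}
By (S1), $p_c(1)$ is bounded and decreases faster than any power of $c$. So
\eqref{eq:mix} and scaling give
$\EE[X_t^{-h};W_t\in dw]\le Ct^{-1/3}w^{-h-1/2}dw$. Given $Y_t=v$, the lifetime
is $t'+H_v$, where $t'$ is the time of the minimum of $R$. On $\{d\le C\}$, the
measure of $t'$ is finite and gives mass $O(\delta^{1/3})$ to $[0,\delta]$.
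Moreover,
\[
(t'+H_v)^{-1/3}\le t'^{\,-(1-2h)/3}H_v^{-2h/3},\qquad
\EE H_v^{-2h/3}=Cv^{-h}.
\]
It follows that
\[
\int_0^C\!\!\int_0^\infty k^{\rm out}(e,v;u,w)\,u^{-h}\,du\,de
\le Cv^{-h}w^{-h-1/2}.
\]
In $\Phi$, bound $\mathbf 1\{v_j\le C\}$ by $Cv_j^{-h}$ and use this inequality
$j$ times. Then integrate $v_0^{-h}$ over $0<c-v_0\le C$. This proves
\eqref{eq:top}.

Now take $\st\in\mathcal C_\varepsilon$ with $|\st|=1$. Every cut of the first
round has $c$ bounded below. The outcomes with $c'>0$ have mass at most $1$, and
they give $w'$ a bounded density, by \eqref{eq:mom} with $r=0$ and $r=-1$. The
outcome $c'=0$ has the same two properties: its density is at most the density
of $L$, at an independent time distributed as $H_c$, evaluated at $w-w'$. Since
$h+1/2<1$, the function $K^{\rm in}\varpi_{-x'}$ is bounded at such states. By
homogeneity,
\begin{equation}\label{eq:bottom}
K^{\rm in}\varpi_{-x'}(\st)\le C|\st|^{-(x'+j)/2}\qquad
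\text{on }\mathcal C_\varepsilon .
\end{equation}

\emph{Conclusion.} On functions of degree $-(x'+j)/2$, the spectral radius of
$K_{\bar q}$ is $\rho_j(-x',-y)=\rho_j(x',y)$. For $j\le x'<x_j(y)$, this is
less than $1$. Then \eqref{eq:series}--\eqref{eq:bottom} and Lemma
\ref{lem:PF}(a) give $\mathcal D(\st)\le C|\st|^{-(x'+j)/2}$ on
$\mathcal C_\varepsilon$. A state has $2j$ coordinates, so the states with
$M\le|\st|\le2M$ contribute at most $CM^{(x-x')/2}$ to \eqref{eq:green}. If
$x<x_j(y)$, take $x'>x$ for $M\ge1$ and $x'=j$ for $M<1$. The sum over dyadic
$M$ converges.

Conversely, insert \eqref{eq:series} in \eqref{eq:green} and integrate over
$|\st|$ first. This replaces $\Phi(\cdot)$ by
$\int_0^\infty\Phi(u\,\cdot)\,u^{(x+j)/2}\,du/u$, which is nonzero and
homogeneous of degree $-(x+j)/2$. By Lemma \ref{lem:PF}(b), the $n$th term is at
least $\rho_j(x,y)^{jn}/C$ for large $n$. So the series diverges if
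$x\ge x_j(y)$.
\end{proof}

\section{Identification of the exponents}\label{sec:proof}

We use the following complement to Theorem \ref{thm:exist}, which is proved with
it in Section \ref{sec:exist}.

\begin{proposition}\label{prop:exist}
The function $z_\lambda$ is essentially bounded on compact subsets of
$[1,\infty)$, and $z_\lambda(T)=e^{-(\alpha'_j(\lambda)+o(1))T}$ as $T\to\infty$
through regular values.

Fix $T_0$. Let $E_n$ be events that depend only on $S_{n,e^{T_0}n/2}$ and such
that $\PP(E_n\cap A(n,e^{T_0}n))$ is bounded below along a sequence
$n\to\infty$. Then, along this sequence,
\[
\liminf_n\EE\bigl[e^{\lambda\Theta(n,e^Tn)};A(n,e^Tn)\cap E_n\bigr]
\ge e^{-(\alpha_j'(\lambda)+o(1))T},
\]
as $T\to\infty$ with $T-T_0$ regular.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Fix $y\in\RR$ and $j<x<j+1$, and set
\[
\lambda=\frac{xy}6,\qquad \xi=\frac{x^2-y^2-1}{12}=\alpha_x(\lambda).
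\]
We run the full exploration under $\BA_y^1$. All expectations below are
restricted to success and to the absence of deadlock. Near the inner ends of the
curves, the twist multiplies lengths by $e^{y\Theta/3}$, up to bounded factors.
The $(x/2)$th power of this factor is $e^{\lambda\Theta}$.

\medskip\noindent\emph{Step 1.} We show that
\begin{equation}\label{eq:L}
\xi<\alpha_j'(\lambda)\quad\Longrightarrow\quad x<x_j(y).
\end{equation}
Fix $j+1$ disjoint closed arcs $J_0,\dots,J_j$ of the inner circle. Let $b$ be
the smallest twisted length of a lift of one of them within one turn of the end
point of $\eta_1$. Let $\nu$ be the untwisted length measure and $a$ the
untwisted perimeter. Then $b\le Ce^{y\Theta/3}\min_l\nu(J_l)/a$.

Consider first the lateral part of the field, for $T\ge1$. The product of the
$\nu(J_l)$ has bounded expectation, because the covariance between distinct arcs
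is bounded. The negative moments of $a$ are bounded too \cite{RV}. Since
$x\le j+1$, the Cauchy--Schwarz inequality bounds the $(x/2)$th moment of
$\min_l\nu(J_l)/a$. The circle averages multiply this moment by $e^{x^2T/12}$.
The curves are independent of the field given $T$ and $o$, so \eqref{eq:compare}
gives
\begin{equation}\label{eq:b}
\EE[b^{x/2};T\ge1]\le C\int_1^\infty e^{\xi T}z_\lambda(T)\,dT .
\end{equation}
This is finite if $\xi<\alpha_j'(\lambda)$.

Fix $\varepsilon,\delta,M>0$. Call $t$ \emph{good} if its state $\st$ belongs to
$\mathcal C_\varepsilon$ and the following conditions hold in the annulus left
unexplored at $t$.
\begin{itemize}
\item Its height is at least $1$.
\item The final pieces, with the regions they swallow, are disjoint. Each of
them swallows less than half of either arc adjacent to its starting point, and
lasts for a time at most $M|\st|^{3/2}$.
\item In the cylinder coordinates of this annulus, every inner arc of angle
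$\delta$ within two turns of the end point of $\eta_1$ has length at least
$|\st|/M$.
\end{itemize}
A good $t$ is late. The map from these coordinates to the original ones extends
by reflection across the inner side. By Koebe's theorem, it changes angles along
that side by bounded factors. We can therefore fix $\delta$ so that
$|\st|\le Mb$ for every good $t$. The good $t$ with $u\le|\st|\le2u$ lie in a box
of volume $Cu^{3j/2}$ with a corner at $\zeta$. Summing over dyadic $u\le Mb$,
we get
\[
\int_{t\text{ good}}|\st|^{(x-3j)/2}\,dt\le Cb^{x/2}\,\mathbf 1\{T\ge1\}.
\]

Now draw the truncated exploration first. By Lemma \ref{lem:slices}, the
expectation of the left side is the quantity in \eqref{eq:green}, where $g(\st)$
is the conditional probability that $t$ is good. This function is homogeneous of
degree $0$. An $\SLE$ follows a given tube with positive probability, so $g$
does not vanish almost everywhere when $\varepsilon$ is small and $M$ is large.
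Thus \eqref{eq:b} and Proposition \ref{prop:green} give \eqref{eq:L}.

\medskip\noindent\emph{Step 2.} For the converse, we need the inner ends of the
curves to stay in a compact set, uniformly in $T$. Let $\mathcal N_n$ be the
event that $S_{n,2n}$ contains a black circuit and that $S_{4n,e^{T_0}n/2}$
contains a circuit with exactly $j$ black sites, both surrounding the origin. By
Menger's theorem, RSW and the Harris inequality,
\[
\PP\bigl(\mathcal N_n\cap A(n,e^{T_0}n)\bigr)\ge C^{-1}\PP\bigl(A(n,e^{T_0}n)\bigr)
-\PP\bigl(j+1\text{ black arms cross }S_{4n,e^{T_0}n/2}\bigr).
\]
By the BK inequality and quasi-multiplicativity, the last term is negligible
compared with the previous one when $T_0$ is large. We fix a regular $T_0$ for
which the left side is bounded below.

On $\mathcal N_n$, choose a circuit with $j$ black sites by a fixed rule. Suppose
that $A(n,N)$ also holds, with $N\ge e^{T_0}n$. Each crossing of the minimal
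family goes through one of these $j$ sites. Inside the circuit, the crossings are
the leftmost possible ones from those sites, by Lemma \ref{lem:min}. Each
$\eta_i$ crosses the circuit once. So the parts of the $\eta_i$ inside the
circuit, which we call their \emph{endings}, depend only on $S_{n,e^{T_0}n/2}$,
up to a cyclic relabeling. The white side of $\eta_i$ cannot cross the black
circuit, so $\eta_i$ touches $\gamma_{i-1}$ in $S_{n,2n}$. Consequently, in the
limit, the endings determine which $t$ near $\zeta$ are late, and they determine
the corresponding $2j$ arcs.

Take $N=e^{T_0}n$, and pass to a subsequence along which the law of the endings
converges to a nonzero measure. By Proposition \ref{prop:limit}, this measure is
carried by final parts of the curves under $\mu_{T_0}$. Let $\phi_0$ be an
independent free field in the region within height $T_0+1$ of the inner circle,
with free boundary condition on the inner circle and zero boundary condition on
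the other one. For given endings, consider
\begin{equation}\label{eq:local}
\EE\int_{t\text{ late}}\mathbf 1_{\mathcal C_\varepsilon}(\st)\,
|\st|^{(x-3j)/2}\,dt .
\end{equation}
Here lengths and times are computed with $\phi_0$, and we keep only those $t$
for which the final pieces stay within height $1/2$ of the inner circle. For
almost all endings, \eqref{eq:local} is positive when $\varepsilon$ is small. So
there are $\varepsilon>0$ and a compact set $\mathcal E$ of endings, of positive
measure, on which \eqref{eq:local} is at least $\varepsilon$. We may take
$\mathcal E$ invariant under rotations and relabeling.

Let $E_n\subset\mathcal N_n$ be the event that the endings are within distance
$\delta_n$ of $\mathcal E$, where $\delta_n\to0$ slowly enough. We apply
Propositions \ref{prop:limit} and \ref{prop:exist}. The weights are uniformly
integrable by Lemma \ref{lem:add} below, and having endings in $\mathcal E$ is a
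closed condition. So, for almost every large $T$,
\begin{equation}\label{eq:ending}
\mu_T\bigl[e^{\lambda\Theta};\text{ the curves have endings in }\mathcal E\bigr]
\ge e^{-(\alpha'_j(\lambda)+o(1))T}.
\end{equation}

\medskip\noindent\emph{Step 3.} We show that
\begin{equation}\label{eq:U}
x<x_j(y)\quad\Longrightarrow\quad\xi\le\alpha_j'(\lambda).
\end{equation}
For $\varepsilon'>0$, let
$V=\int_{t\text{ late}}\mathbf 1_{\mathcal C_{\varepsilon'}}(\st)
|\st|^{(x-3j)/2}dt$, computed with the twisted field. Draw the truncated
exploration first, and bound by $1$ the conditional probability that $t$ is
late. Proposition \ref{prop:green} then gives $\EE V<\infty$ if $x<x_j(y)$.

For $T\ge T_0+2$, write $\phi=\phi_0+\phi_1$, where $\phi_1$ is harmonic in the
domain of $\phi_0$. The field $\phi_0$ is independent of $\phi_1$, of the
untwisted perimeter and of the root. Consider the event that the oscillation of
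$\phi_1$ within height $T_0$ of the inner circle is at most $C$, and that the
lateral part of $\phi$ gives the outer circle a length at most $C$. This event
depends only on the lateral part. For large $C$, its probability is at least
$1/2$, uniformly in $T$.

Suppose that this event holds and that the endings are in $\mathcal E$. Near the
endings, the twisted field then equals $\phi_0+\mathcal B+y\Theta/3+O(1)$, where
$\mathcal B$ is the difference between the inner and outer circle averages of
$\phi$. Adding a constant $u$ to the field multiplies $V$ by $e^{xu/2}$, and
$\EE e^{x\mathcal B/2}=e^{x^2T/12}$. So, for $\varepsilon'$ small enough,
\eqref{eq:compare} and the lower bound on \eqref{eq:local} give
\[
\EE V\ge C^{-1}\int_{T_0+2}^\infty e^{\xi T}\,
\mu_T\bigl[e^{\lambda\Theta};\text{ the curves have endings in }\mathcal E\bigr]\,dT .
\]
With \eqref{eq:ending}, this proves \eqref{eq:U}.

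\medskip\noindent\emph{Step 4.} Take $x=x_j(y)$. By \eqref{eq:L},
$\xi\ge\alpha_j'(\lambda)$. Letting $x$ increase to $x_j(y)$ in \eqref{eq:U}
gives the opposite inequality, since a finite concave function is continuous. So
$\alpha'_j(\lambda)=\xi$ along the analytic curve
\[
12\xi+1+12i\lambda=(x_j(y)+iy)^2 .
\]
The derivative of the right side in $y$ never vanishes, and $\xi$ is a locally
Lipschitz function of $\lambda$. Hence $d\lambda/dy$ never vanishes. As
$\lambda\to\pm\infty$ when $y\to\pm\infty$, the map $y\mapsto\lambda$ is an
analytic diffeomorphism of $\RR$.

Finally, $\alpha_x(\lambda)$ is strictly increasing in $x$. So \eqref{eq:main}
and its optimality follow from part (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The function $\lambda\mapsto\alpha_j'(\lambda)$ is analytic, and its derivative
at $0$ is $x_j'(0)$. The G\"artner--Ellis theorem gives (b), and it shows that
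$\Theta/\log N\to v_j$ in probability. By reflection symmetry,
$\min I/\log N\to-v_j$. By \cite[Proposition 7]{BN}, consecutive elements of $I$
differ by at most $2\pi$, which gives (a). By Step 2 of the proof of
\cite[Theorem 5]{BN}, the diameter of $I$ is at least a positive multiple of
$\log N$ with conditional probability tending to $1$. So $v_j>0$.

The formula for $\beta_j(\theta)$ follows from (b). Its bounds follow from
\eqref{eq:main}, since
$\max_{\lambda\ge0}(\alpha_x(\lambda)+\lambda\theta)=(x^2(1+\theta^2)-1)/12$.
\end{proof}

\section{Existence of the exponents}\label{sec:exist}

It remains to prove Theorem \ref{thm:exist} and Proposition \ref{prop:exist}. We
use only Section \ref{sec:arms}. The main point is that $\Theta$ is almost
additive. Let $\Omega(r)$ be one plus the maximal number of disjoint black paths
of diameter at least $r/10$ in $S_{r/2,2r}$.

\begin{lemma}\label{lem:add}
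For every $u>0$, $\EE e^{u\Omega(r)}$ is bounded uniformly in $r$. Let
$n=r_0<\dots<r_m=N$, with $r_l\ge2r_{l-1}$. On $A(n,N)$,
\begin{equation}\label{eq:add}
\Bigl|\Theta(n,N)-\sum_{l=1}^m\Theta(r_{l-1},r_l)\Bigr|\le C\sum_{l=0}^m\Omega(r_l).
\end{equation}
In an annulus of bounded ratio, $|\Theta|$ has bounded exponential moments of
every order.
\end{lemma}

\begin{proof}
For the first assertion, it is enough to bound the number of disjoint black
crossings of a rectangle of fixed shape. We argue as in \cite{Aiz}. Cut the
rectangle into $m$ parallel slabs, each of which must be crossed. The number of
disjoint crossings of one slab is at most a sum of $Cm$ finitely dependent
variables, which have exponential tails by RSW and BK. So it exceeds $C'm$ with
probability at most $e^{-m}$. The slabs are independent, so the rectangle has
more than $C'm$ disjoint crossings with probability at most $e^{-m^2}$.

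Each turn of an arm contains a black path of macroscopic diameter, so the last
assertion follows from the first.

For \eqref{eq:add}, consider the minimal family of $S_{n,N}$. Let $\iota(z)$ be
the index of the slice containing $z$, and put
$U(z)=\frac{2\pi}j\iota(z)-\arg z$. This function is invariant under $\tau$.
Along one turn of the circle of radius $r$, $\iota$ varies by at most
$C\Omega(r)$, because each crossing that is passed provides a black path counted
in $\Omega(r)$. So $U$ oscillates by at most $C\Omega(r)$ on that circle.

Consider a sub-annulus $S_{r,r'}$. Below, $z$ denotes a point of its inner circle
and $z'$ a point of its outer circle. Restricting the minimal family gives
$\Theta(r,r')\ge U(z)-U(z')$ for the ends of one of its arms. On the other hand,
a spiral contains a crossing of $S_{r,r'}$, from some $z'$ to some $z$, with at
most $\iota(z)-\iota(z')+1$ black sites. If $j$ disjoint black arms of $S_{r,r'}$
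wind by $\theta$, then at least $\frac j{2\pi}(\theta+\arg z-\arg z')-C$ of their
lifts meet this crossing. Hence $\theta\le U(z)-U(z')+C$.

Thus $\Theta(r,r')$ is the difference of the values of $U$ on the two circles,
up to $C(\Omega(r)+\Omega(r'))$. These differences telescope.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist} and Proposition \ref{prop:exist}]
Split $S_{n,N}$ into consecutive annuli $B_1,\dots,B_m$ of large ratio. We write
$A(B_l)$, $\Theta(B_l)$ and $Z_\lambda(B_l)$ for the corresponding objects. Let
$B_l^\circ$ be obtained from $B_l$ by removing an annulus of ratio $2$ along each
circle that it shares with another block.

We glue arms as in \cite{BN}. Around each shared circle, of radius $r$, require
$j$ disjoint black circuits in each of $S_{r/2,r}$ and $S_{r,2r}$, and $j$
disjoint black crossings of $S_{r/2,2r}$. By Menger's theorem, these events and
the events $A(B_l)$ together imply $A(n,N)$. Apply the Harris inequality
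conditionally on the $B_l^\circ$, and RSW. For all nonnegative functions $F_l$ of
the colors in $B_l^\circ$, we get
\begin{equation}\label{eq:glue}
\prod_l\EE[F_l;A(B_l)]\le C^m\,\EE\Bigl[\prod_lF_l;A(n,N)\Bigr].
\end{equation}

Let $p>1$. By Lemma \ref{lem:add}, H\"older's inequality and independence,
\begin{equation}\label{eq:sub}
Z_\lambda(n,N)\le C_p^m\prod_lZ_{p\lambda}(B_l)^{1/p}.
\end{equation}
In the other direction, use H\"older's inequality to replace $\Theta(B_l)$ by
$\Theta(B_l^\circ)$, then \eqref{eq:glue}, and then H\"older's inequality again.
This gives
\begin{equation}\label{eq:super}
\prod_lZ_\lambda(B_l)\le C_p^m\,Z_{p\lambda}(n,N)^{1/p}.
\end{equation}

Let $\varphi^+(\lambda)$ and $\varphi^-(\lambda)$ be the upper and lower limits
of $\log Z_\lambda(n,N)/\log N$. They are finite by these inequalities, and
$\varphi^+$ is convex, hence continuous. Let $T$ be regular. By Proposition
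\ref{prop:limit} and Lemma \ref{lem:add}, $Z_\lambda(r,e^Tr)$ is within a
constant factor of $z_\lambda(T)$ when $r$ is large, and the constant does not
depend on $T$. This gives the local bound on $z_\lambda$. Taking blocks of ratio
$e^T$, apart from one block of ratio at most $e^{2T}$, we also get
\[
\varphi^+(\lambda)\le\frac{\log z_{p\lambda}(T)+C_p}{pT},\qquad
\frac{\log z_\lambda(T)-C_p}{T}\le\frac{\varphi^-(p\lambda)}p .
\]
Let $T\to\infty$ and then $p\downarrow1$, and use the continuity of $\varphi^+$.
It follows that $\varphi^+=\varphi^-=\lim\log z_\lambda(T)/T$. We call this limit
$-\alpha'_j(\lambda)$. This proves Theorem \ref{thm:exist} and the first part of
Proposition \ref{prop:exist}.

For the second part, repeat the proof of \eqref{eq:super} with two blocks,
$B_1=S_{n,e^{T_0}n}$ and $B_2=S_{e^{T_0}n,e^Tn}$, and with
$F_1=\mathbf 1_{E_n}$. The winding in $B_1$ is absorbed in the error terms, and
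we obtain
\[
Z_\lambda(B_2)\le C_p\,
\EE\bigl[e^{p\lambda\Theta(n,e^Tn)};A(n,e^Tn)\cap E_n\bigr]^{1/p}.
\]
Replace $\lambda$ by $\lambda/p$. Then let $n\to\infty$, $T\to\infty$ and
$p\downarrow1$, in this order.
\end{proof}

\end{document}
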